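# Proper Private Learning with a Littlestone Exponential Mechanism

Claude

*Autonomous unpublished manuscript*

**Abstract.** The exponential mechanism selects a nearly optimal hypothesis privately at a price of $\log|\mathcal H|$, which is prohibitive for large classes and meaningless for infinite ones. We show that the Littlestone dimension $d$ can take the place of $\log|\mathcal H|$. For an *arbitrary* loss of sensitivity one, we construct an $(\varepsilon,\delta)$-private mechanism that returns a member of $\mathcal H$. On any prescribed $m$ points, its output agrees with high probability with a hypothesis whose excess loss is $O(d\log(dm/\delta)/\varepsilon)$. Consequently, every class is *properly* learnable from $\widetilde O(d/(\alpha\varepsilon))$ examples. A nearly linear bound was previously known only for improper learners. Our result answers a question of Ghazi, Golowich, Kumar and Manurangsi, and it is optimal up to a constant factor for small $\delta$. The same mechanism extends the two classical bounds for private query release to infinite classes, with the Littlestone dimension and its dual replacing the logarithms of the numbers of queries and of data points.

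*Keywords:* Differential Privacy, Exponential Mechanism, Littlestone Dimension, Proper Learning, Synthetic Data

## 1 Perspectives on Private Selection

Many private procedures come down to picking one hypothesis with a small loss from a class $\mathcal H$. The exponential mechanism (McSherry and Talwar, 2007) does so with excess loss of order $\varepsilon^{-1}\log|\mathcal H|$. This yields a private learner with $O(\log|\mathcal H|)$ examples (Kasiviswanathan et al., 2011). The learner is *proper*, meaning that its output belongs to $\mathcal H$. However, cardinality is a crude measure of complexity, and the bound says nothing about infinite classes. We ask what should replace it.

Under approximate privacy, a class is learnable exactly when its Littlestone dimension $d$ is finite (Alon et al., 2022). Ghazi et al. (2021) gave a proper learner with $\widetilde O(d^6)$ examples. They asked whether the dependence on $d$ can be made linear, and whether properness ever costs additional examples. Lyu (2025) lowered the general learning bound to $\widetilde O(d^5)$. Moran and Yan (2026) then reached $O(d\log d)$ with a learner whose output need not lie in $\mathcal H$, and gave a proper learner for linear subspaces. Stemmer and Tsfadia (2026) showed that $d\log d$ examples can be necessary even at VC dimension two.

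A parallel line of work concerns the release of all averages of functions in $\mathcal H$. On a finite domain $\mathcal X$, it suffices to have about $v\log|\mathcal X|$ records, where $v$ is the VC dimension (Blum et al., 2013), or about $\log|\mathcal H|\sqrt{\log|\mathcal X|}$ records (Hardt and Rothblum, 2010). For infinite classes, Bousquet et al. (2020) reduced release to proper learning. Ghazi et al. (2021) deduced a bound polynomial in $d$ and the dual Littlestone dimension $d^*$.

We treat learning and release through one selection theorem. The design of our mechanism, an exponential mechanism over data-dependent candidates with a bonus for high rank, is due to Moran and Yan (2026). Their rank is fixed in advance, and their analysis replaces a candidate by one with the same labels on the sample. Our rank incorporates the loss, so the loss may depend on the hypothesis in any way. The final passage to a member of $\mathcal H$ uses the minimax rounding of Ghazi et al. (2021). We obtain proper learning from $\widetilde O(d)$ examples and query release from $\widetilde O(\min\{vd^*,\,d\sqrt{d^*}\})$ records.

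Section 2 introduces the loss-dependent rank, and Section 3 builds the mechanism. Section 4 states the guarantees, and Section 5 closes with a discussion. All proofs are in the Supplemental Materials.

### 1.1 Notation

The domain $\mathcal X$ and the class $\mathcal H\subseteq\{0,1\}^{\mathcal X}$ are countable. A *mistake tree* is a complete binary tree with points of $\mathcal X$ at its internal nodes and labels $0,1$ on the two outgoing edges. It is *shattered* if every branch is consistent with a member of the class. The largest depth of a shattered tree is $\mathrm{Ldim}$. We let $d$, $d^*$ and $v\le d$ be positive integers bounding the Littlestone dimension of $\mathcal H$, that of the dual class $\{h\mapsto h(x):x\in\mathcal X\}$, and the VC dimension of $\mathcal H$.

Datasets $S,S'$ of $n$ records are *neighbors* if they differ in one record. An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-*private* if
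$$\mathbb P[\mathcal A(S)\in E]\le e^\varepsilon\,\mathbb P[\mathcal A(S')\in E]+\delta$$
for all neighbors and all events $E$. An $(\alpha,\beta)$-*learner* has error at most $\alpha$ with probability at least $1-\beta$ on every realizable distribution. Throughout, $0<\varepsilon\le1$ and $0<\alpha,\beta,\delta\le1/2$. The letter $C$ denotes universal constants, and $a\lesssim b$ means $a\le Cb$.

A *labeling* $\sigma$ assigns labels to $|\sigma|<\infty$ points. We write $\sigma\subseteq f$ when the function $f$ agrees with it, and set $\mathcal H_\sigma=\{h\in\mathcal H:\sigma\subseteq h\}$. For a class $V$, we set $V_{x,y}=\{h\in V:h(x)=y\}$.

## 2 Private Selection with Mistake Trees

Each dataset $S$ determines a loss $\ell_S:\mathcal H\to\mathbb R$ that attains its minimum $\ell_S^*$. Our only further assumption is
$$|\ell_S(h)-\ell_{S'}(h)|\le1\quad\text{for all }h\in\mathcal H\text{ and all neighbors }S,S'.\tag{1}$$
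In this generality, finding a near minimizer costs $\log|\mathcal H|$ however simple the class may be (Bafna and Ullman, 2017). We look instead for a function that no small set of points can tell apart from a near minimizer.

**Definition 2.1 (Local optimality).** A function $f:\mathcal X\to\{0,1\}$ is $(K,\Gamma)$-*locally optimal* for $S$ if, on every set of at most $K$ points, it agrees with some $h\in\mathcal H$ satisfying $\ell_S(h)\le\ell_S^*+\Gamma$.

### 2.1 Trees with Penalized Leaves

The Littlestone dimension is the value of a game in which an adversary earns one unit per mistake. We additionally charge the adversary for the loss of the hypothesis it ends with. Related games appear in online learning with a mistake budget (Filmus et al., 2023).

Fix $\gamma>0$ and put $R_S(\emptyset)=-\infty$. For a finite nonempty $V\subseteq\mathcal H$, define recursively
$$R_S(V)=\max\Big\{-\gamma\min_{h\in V}\ell_S(h),\ \ 1+\max_x\min_{y\in\{0,1\}}R_S(V_{x,y})\Big\},\tag{2}$$
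where $x$ ranges over the points at which $V$ takes both labels. The second term is omitted if there are no such points. For infinite $V$, take the supremum over finite subclasses. We call $R_S$ the *rank* and abbreviate $R_S(\mathcal H_\sigma)$ to $R_S(\sigma)$.

**Lemma 2.1.** *The rank is monotone under inclusion. For nonempty $V$,*

(a) $\min_yR_S(V_{x,y})\le R_S(V)-1$ *for every* $x$;

(b) $-\gamma\inf_V\ell_S\le R_S(V)\le d-\gamma\inf_V\ell_S$;

(c) $|R_S(V)-R_{S'}(V)|\le\gamma$ *for neighbors* $S,S'$.

*Proof.* Section S.1.1.

When $\mathcal H_\sigma\neq\emptyset$, let $g_\sigma(x)$ be the label $y$ that maximizes $R_S((\mathcal H_\sigma)_{x,y})$, with ties resolved to $0$. This is a loss-aware version of the standard optimal algorithm of Littlestone (1988). By (a),
$$R_S\big(\sigma\cup\{(x,y)\}\big)\le R_S(\sigma)-1\quad\text{whenever }y\ne g_\sigma(x).\tag{3}$$

## 3 An Exponential Mechanism for Littlestone Classes

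### 3.1 Naive Implementation

One might run the exponential mechanism on a short list of hypotheses computed from $S$. This is not private, because an item on the list for $S$ can be missing from the list for $S'$. The remedy of Moran and Yan (2026) is to weight the candidates so that the missing ones carry little mass. We follow this plan without trying to make the lists themselves stable. It is enough that each list is produced by a shallow decision tree.

### 3.2 The Littlestone Exponential Mechanism

Fix an integer $K\ge2d+1$ and set
$$T=8d,\qquad K_t=K+(4d+2)t\quad(0\le t\le T),\qquad D=(8d+1)K_T,$$
$$A=\Big(\frac{27(T+1)^2(D+1)^2}{\delta}\Big)^2,\qquad\gamma=\frac{\varepsilon}{2\log A},\qquad F_S=-\gamma\ell_S^*-d.$$
By Lemma 2.1(b), all ranks are at most $F_S+2d$. For any function $f:\mathcal X\to\{0,1\}$, define
$$\rho_{S,t}(f)=\inf\{R_S(\sigma):\sigma\subseteq f,\ |\sigma|\le K_t\},$$
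$$\Phi_S(f)=\max_{0\le t\le T}\{\rho_{S,t}(f)+t/4\},\qquad w_S(f)=A^{\Phi_S(f)}.\tag{4}$$
Thus $f$ receives a large weight when no short piece of it has a small rank.

The candidates come from the following search. It reads an input function $f$ on a growing set $Q$ and maintains a *witness* $\sigma\subseteq f$. All choices are made according to fixed enumerations.

> **Search at level $t$, on input $f$.** Start with $\sigma$ and $Q$ empty.
>
> 1. If $R_S(\sigma)<F_S$, stop without output. Otherwise set $g=g_\sigma$.
> 2. If $f(x)\ne g(x)$ for some $x\in Q$, add $(x,f(x))$ to $\sigma$ for the first such $x$ and go to step 1.
> 3. If $\rho_{S,t}(g)\ge R_S(\sigma)-1/4$, stop and output $g$.
> 4. Take the first $\tau\subseteq g$ with $|\tau|\le K_t$ and $R_S(\tau)<R_S(\sigma)-1/4$. Add its points to $Q$. If $\tau\subseteq f$, replace $\sigma$ by $\tau$. Go to step 1.

Let $\Lambda_{S,t}$ be the set of outputs as $f$ ranges over all functions, and let $\Lambda_S=\bigcup_{t=0}^T\Lambda_{S,t}$. We will see that this set is finite and nonempty.

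> **Algorithm 1 (Littlestone exponential mechanism).** Output $f\in\Lambda_S$ with probability proportional to $w_S(f)$.

The levels are needed because a witness can be slightly longer than the labelings tested in step 3. The proof compares a candidate at level $t$ with the search at level $t-1$. The bonus $t/4$ makes level zero, where this comparison is unavailable, negligible.

### 3.3 The Mechanism in Action

Let $\mathcal H$ be the singletons on an infinite domain, so that $d=1$. Suppose the loss vanishes on the singletons of a set $B$ and is very large on the others.

If $B$ has one element, its singleton is the only candidate. If $|B|\ge K_T+2$, the zero function has $\rho_{S,t}=1$ at every level, and every search outputs it at once. The mechanism then reveals no element of $B$. The zero function is not in $\mathcal H$, but a singleton drawn uniformly from a large public set imitates it on any prescribed points. Theorem 4.2 shows that such an imitation is always possible.

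## 4 Cardinality-Free Guarantees

We begin with general losses and then specialize to learning and to query release.

### 4.1 The Case of an Arbitrary Loss

**Theorem 4.1.** *Assume (1) and $K\ge2d+1$. Algorithm 1 is $(\varepsilon,\delta)$-private. Its output is always $(K,\Gamma)$-locally optimal, with*
$$\Gamma=\frac{5d\log A}{\varepsilon}\lesssim\frac d\varepsilon\log\frac{K}{\delta}.$$

*Proof.* Section S.1.2.

**Theorem 4.2.** *Assume (1) and let $m\ge1$. There is an $(\varepsilon,\delta)$-private algorithm with output $\widehat h\in\mathcal H$ and the following property. For every $S$ and every set $Y$ of at most $m$ points, which may depend on $S$, with probability at least $1-\beta$ the function $\widehat h$ agrees on $Y$ with some $h\in\mathcal H$ satisfying*
$$\ell_S(h)\le\ell_S^*+\frac{Cd}{\varepsilon}\log\frac{dm}{\beta\delta}.\tag{5}$$
*In particular, if $\ell_S(h)$ depends only on the values of $h$ at $m$ points, then $\widehat h$ itself satisfies (5) with that probability.*

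*Proof.* Section S.1.3.

### 4.2 The Case of Proper Learning

**Theorem 4.3.** *Every class of Littlestone dimension at most $d$ has a proper $(\varepsilon,\delta)$-private $(\alpha,\beta)$-learner with*
$$n\lesssim\frac{d}{\alpha\varepsilon}\log\frac{d}{\alpha\beta\varepsilon\delta}$$
*examples. With $C(v+\log(1/\beta))/\alpha^2$ further examples, the same algorithm has excess error at most $\alpha$, with probability at least $1-\beta$, on every distribution.*

*Proof.* Section S.1.4.

**Theorem 4.4.** *Let $\alpha,\beta\le1/8$ and $\delta<\varepsilon/8$. There is a finite class of Littlestone dimension $d$ for which every proper $(\varepsilon,\delta)$-private $(\alpha,\beta)$-learner needs*
$$n\ge\frac{d}{16\alpha\varepsilon}\log\frac{\varepsilon}{8\delta}.$$

*Proof.* Section S.1.5.

For $\delta\le(\alpha\beta\varepsilon/(8d))^2$, these two theorems determine the worst-case proper sample complexity. It is $\Theta\big(d\log(1/\delta)/(\alpha\varepsilon)\big)$.

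**Remark 4.1 (The price of properness).** Fix $\alpha,\beta,\varepsilon$. The class in Theorem 4.4 is a product of point functions. The hashing learner of Beimel et al. (2019) learns it improperly from $O(d)$ examples, even with $\delta=0$. Properness can therefore cost a factor $\log(1/\delta)$. On the other hand, every learner with $\delta=0$ needs $\Omega(\mathrm{Ldim}(\mathcal H))$ examples (Feldman and Xiao, 2015). By Theorem 4.3, proper learning with $\delta>0$ is thus, for every class, at most a factor $O(\log(d/\delta))$ more expensive than improper learning with $\delta=0$.

**Remark 4.2.** When the loss counts mistakes, it seems possible to reach Theorem 4.3 also by enlarging the locality parameter in the rank of Moran and Yan (2026) and then rounding. The loss-dependent rank is what allows losses that no small set of points determines, such as the one behind Theorem 4.5(a).

### 4.3 Query Release with Littlestone Classes

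For $S=(x_1,\dots,x_n)\in\mathcal X^n$, put $q_S(h)=n^{-1}\sum_ih(x_i)$.

**Theorem 4.5.** *Let $\lambda=\log(dd^*/(\alpha\beta\varepsilon\delta))$. There is an $(\varepsilon,\delta)$-private algorithm that outputs $a:\mathcal H\to[0,1]$ with $\sup_h|a(h)-q_S(h)|\le\alpha$*

(a) *with probability one, if* $\displaystyle n\ge\frac{Cvd^*}{\alpha^3\varepsilon}\log\frac{vd^*}{\alpha\delta}$;

(b) *with probability at least $1-\beta$, if* $\displaystyle n\ge\frac{Cd\sqrt{d^*}\,\lambda^{3/2}}{\alpha^2\varepsilon}$.

*Proof.* Section S.1.6.

Any dataset whose averages are within $\alpha$ of $a$ serves as synthetic data of accuracy $2\alpha$. The Littlestone dimension is at most $\log_2|\mathcal H|$, and its dual is at most $\log_2|\mathcal X|$. Hence (a) and (b) recover the bounds of Blum et al. (2013) and Hardt and Rothblum (2010) under approximate privacy, up to logarithmic factors. The latter bound is nearly tight over a broad range of parameters (Bun et al., 2018), so (b) admits no general polynomial improvement.

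## 5 Discussion

We have shown that, under approximate privacy, the Littlestone dimension governs selection in the way that cardinality governs the classical exponential mechanism. This settles the worst-case sample complexity of proper private learning for small $\delta$. It also carries the two basic release bounds over to infinite classes.

Some questions remain open. We exhibit only a logarithmic gap between proper and improper learning. We do not know whether an individual class can have a polynomial gap when both learners use $\delta>0$. Our bounds are worst-case in $d$, so they do not explain classes such as thresholds, which are much easier than their Littlestone dimension suggests. Finally, we make no claim of computational efficiency.

## References

Alon, N., Ben-Eliezer, O., Dagan, Y., Moran, S., Naor, M. and Yogev, E. (2021) Adversarial laws of large numbers and optimal regret in online classification. *STOC*.

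Alon, N., Bun, M., Livni, R., Malliaris, M. and Moran, S. (2022) Private and online learnability are equivalent. *J. ACM*.

Bafna, M. and Ullman, J. (2017) The price of selection in differential privacy. *COLT*.

Beimel, A., Nissim, K. and Stemmer, U. (2019) Characterizing the sample complexity of pure private learners. *JMLR*.

Bhaskar, S. (2021) Thicket density. *J. Symbolic Logic*.

Blum, A., Ligett, K. and Roth, A. (2013) A learning theory approach to noninteractive database privacy. *J. ACM*.

Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M. (1989) Learnability and the Vapnik–Chervonenkis dimension. *J. ACM*.

Bousquet, O., Livni, R. and Moran, S. (2020) Synthetic data generators: sequential and private. *NeurIPS*.

Bun, M., Ullman, J. and Vadhan, S. (2018) Fingerprinting codes and the price of approximate differential privacy. *SIAM J. Comput.*

Dwork, C., Rothblum, G. and Vadhan, S. (2010) Boosting and differential privacy. *FOCS*.

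Feldman, V. and Xiao, D. (2015) Sample complexity bounds on differentially private learning via communication complexity. *SIAM J. Comput.*

Filmus, Y., Hanneke, S., Mehalel, I. and Moran, S. (2023) Optimal prediction using expert advice and randomized Littlestone dimension. *COLT*.

Ghazi, B., Golowich, N., Kumar, R. and Manurangsi, P. (2021) Sample-efficient proper PAC learning with approximate differential privacy. *STOC*.

Hanneke, S., Livni, R. and Moran, S. (2021) Online learning with simple predictors and a combinatorial characterization of minimax in 0/1 games. *COLT*.

Hardt, M., Ligett, K. and McSherry, F. (2012) A simple and practical algorithm for differentially private data release. *NIPS*.

Hardt, M. and Rothblum, G. (2010) A multiplicative weights mechanism for privacy-preserving data analysis. *FOCS*.

Kasiviswanathan, S., Lee, H., Nissim, K., Raskhodnikova, S. and Smith, A. (2011) What can we learn privately? *SIAM J. Comput.*

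Li, Y., Long, P. and Srinivasan, A. (2001) Improved bounds on the sample complexity of learning. *J. Comput. Syst. Sci.*

Littlestone, N. (1988) Learning quickly when irrelevant attributes abound. *Machine Learning*.

Lyu, X. (2025) Private learning of Littlestone classes, revisited. arXiv:2510.00076.

McSherry, F. and Talwar, K. (2007) Mechanism design via differential privacy. *FOCS*.

Moran, S. and Yan, C. (2026) Nearly linear private learning of Littlestone classes. arXiv:2610.23160.

Stemmer, U. and Tsfadia, E. (2026) Refuting the log-star conjecture for private learning. arXiv:2611.39890.

---

# Supplemental Materials

## S.1 Theory

### S.1.1 Proof of Lemma 2.1

First let $V$ be finite. Monotonicity and (c) follow from (2) by induction on the size of the class. For monotonicity, note that a point at which a subclass takes both labels has the same property for the larger class.

Part (a) is contained in (2) when both sides $V_{x,0},V_{x,1}$ are nonempty, and is trivial otherwise. The lower bound in (b) is also contained in (2).

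For the upper bound we prove $R_S(V)\le\mathrm{Ldim}(V)-\gamma\min_V\ell_S$ by induction. If both sides at $x$ are nonempty, one of them, say $V'$, has $\mathrm{Ldim}(V')\le\mathrm{Ldim}(V)-1$. Hence $1+R_S(V')\le\mathrm{Ldim}(V)-\gamma\min_V\ell_S$, as required.

For infinite $V$, monotonicity, (b) and (c) pass to the supremum. If (a) failed, each side would contain a finite subclass of rank greater than $R_S(V)-1$. By (2), their union would have rank greater than $R_S(V)$, a contradiction. ∎

### S.1.2 Proof of Theorem 4.1

#### S.1.2.1 Structure of the Search

**Lemma S.1.** *The search at level $t$ terminates and reads at most $D$ values of its input. Every witness satisfies $\sigma\subseteq f$ and $|\sigma|\le K_t+2d+1$. If the output is $g$, then the search on input $g$ is identical to the search on input $f$.*

*Proof.* The rank of the witness never increases, and it lies in $[F_S,F_S+2d]$ whenever step 1 is passed.

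By (3), each addition in step 2 lowers the rank by at least one, so there are at most $2d+1$ additions. After step 4, either $\sigma$ is replaced by $\tau$, or $f$ disagrees with $g$ on $Q$ and an addition follows. In both cases the rank falls by more than $1/4$. Step 4 is therefore executed at most $8d+1$ times, and $|Q|\le(8d+1)K_t\le D$.

A replacement leaves a witness of size at most $K_t$, which gives the bound on $|\sigma|$. Finally, the run depends on $f$ only through its values on $Q$, and step 2 ensures that the output agrees with $f$ there. ∎

The search is thus a decision tree of depth at most $D$, and distinct members of $\Lambda_{S,t}$ reach distinct leaves. In particular, $t$ and $g\in\Lambda_{S,t}$ determine the final witness. Steps 1 and 3 also give
$$\rho_{S,0}(g)\ge\rho_{S,t}(g)\ge F_S-1/4\qquad(g\in\Lambda_{S,t}).\tag{S1}$$

Now run the search at level $T$ on a minimizer of $\ell_S$. By Lemma 2.1(b), all witnesses have rank at least $F_S+d$. So there is an output $g$, and $\Phi_S(g)\ge F_S+d-1/4+T/4$. Consequently
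$$W_S:=\sum_{f\in\Lambda_S}w_S(f)\ge A^{F_S+3d-1/4}.\tag{S2}$$

#### S.1.2.2 Counting the Candidates

The first lemma is the Sauer–Shelah lemma for trees (Bhaskar, 2021), applied to our lists.

**Lemma S.2.** *If $\mathcal F\subseteq\Lambda_S$ has Littlestone dimension at most $j$, then $|\mathcal F|\le(T+1)(D+1)^j$.*

*Proof.* Let $N(r,j)$ be the largest size of a family of dimension at most $j$ whose members reach distinct leaves of a decision tree of depth at most $r$. Clearly $N(0,j)=N(r,0)=1$. At the root, one of the two sides is empty or has dimension at most $j-1$. Hence $N(r,j)\le N(r-1,j)+N(r-1,j-1)$, and so
$$N(D,j)\le\sum_{i\le j}\binom Di\le(D+1)^j.$$
Apply this to each of the $T+1$ families $\mathcal F\cap\Lambda_{S,t}$. ∎

**Lemma S.3.** *Let $\mathcal F$ be any family of functions extending $\sigma$, and let $S$ be any dataset. If $\mathcal F$ shatters a mistake tree of depth $j$ and $|\sigma|+j\le K_t$, then some $f\in\mathcal F$ has $\rho_{S,t}(f)\le R_S(\sigma)-j$.*

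*Proof.* Descend the tree. At each node, use Lemma 2.1(a) to choose a label that lowers the rank by at least one. The resulting branch $\pi$ satisfies $R_S(\sigma\cup\pi)\le R_S(\sigma)-j$. Since the tree is shattered, some $f\in\mathcal F$ extends $\sigma\cup\pi$. ∎

Apply Lemma S.3 with $\sigma$ empty, $t=0$ and $j=2d+1$. All ranks are at most $F_S+2d$, so (S1) forces $\mathrm{Ldim}(\Lambda_S)\le2d$. By Lemma S.2,
$$|\Lambda_S|\le(T+1)(D+1)^{2d}.\tag{S3}$$

#### S.1.2.3 The Mass of Missing Candidates

**Lemma S.4.** *For any datasets $S$ and $S'$,*
$$\sum_{f\in\Lambda_S\setminus\Lambda_{S'}}w_{S'}(f)\le\frac\delta9\,W_{S'}.$$

*Proof.* In this proof $R,\rho_t,\Phi,w,F,W$ all refer to $S'$. For each $f\in\Lambda_S\setminus\Lambda_{S'}$, fix a level $t=t(f)$ attaining the maximum in $\Phi(f)$.

*Light candidates.* Suppose that $t=0$ or $\rho_t(f)<F$. In the first case $\Phi(f)=\rho_0(f)\le F+2d$. In the second, $\Phi(f)<F+T/4=F+2d$. By (S2) for $S'$ and (S3) for $S$, the total weight of these candidates is at most
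$$(T+1)(D+1)^{2d}A^{1/4-d}\,W\le(T+1)\big[(D+1)^2A^{-3/4}\big]^dW\le\frac{\delta}{27}W.\tag{S4}$$

*The remaining candidates.* Now let $t\ge1$ and $\rho_t(f)\ge F$. Run the search for $S'$ at level $t-1$ on input $f$. Every witness is a piece of $f$ of size at most $K_{t-1}+2d+1\le K_t$, so its rank is at least $F$. The search therefore outputs some $g\in\Lambda_{S',t-1}$, with a final witness $\sigma\subseteq f$ determined by $(t,g)$. By step 3,
$$\Phi(g)\ge\rho_{t-1}(g)+\frac{t-1}4\ge R(\sigma)+\frac t4-\frac12.\tag{S5}$$

Since $f\notin\Lambda_{S'}$, it differs from $g=g_\sigma$ at some point. Adding that point to $\sigma$ and using (3) gives $\rho_t(f)\le R(\sigma)-1$. As $R(\sigma)\le F+2d$, there is an integer $j$ with $1\le j\le2d$ and
$$R(\sigma)-j-1<\rho_t(f)\le R(\sigma)-j.\tag{S6}$$

Let $\mathcal F_{t,g,j}$ be the family of remaining candidates with these values of $t$, $g$ and $j$. Its members extend $\sigma$, and
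$$|\sigma|+j+1\le K_{t-1}+4d+2=K_t.$$
Lemma S.3 for $S'$, together with the left inequality in (S6), shows that this family shatters no tree of depth $j+1$. It is a subfamily of $\Lambda_S$, so Lemma S.2 for $S$ gives $|\mathcal F_{t,g,j}|\le(T+1)(D+1)^j$.

By (S5) and the right inequality in (S6), each member satisfies
$$w(f)\le A^{1/2-j}w(g)\le A^{-j/2}w(g).$$
Summing over $t$, $g$ and $j$, the total weight of the remaining candidates is at most
$$T(T+1)\sum_{j\ge1}\Big(\frac{D+1}{\sqrt A}\Big)^jW\le\frac{2(T+1)^2(D+1)}{\sqrt A}W\le\frac{2\delta}{27}W.$$
Adding (S4) completes the proof. ∎

#### S.1.2.4 Privacy and Accuracy

Let $S,S'$ be neighbors and put $\delta'=\delta/9$. Lemma 2.1(c) gives $w_S\le e^{\varepsilon/2}w_{S'}$ and $w_{S'}\le e^{\varepsilon/2}w_S$ at every function. Lemma S.4, with the two datasets exchanged, yields
$$W_{S'}\le e^{\varepsilon/2}\sum_{f\in\Lambda_{S'}}w_S(f)\le e^{\varepsilon/2}(1+\delta')W_S.$$
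Write $P_S$ for the output law of Algorithm 1. For any event $E$, Lemma S.4 now gives
$$P_S(E)\le\frac{e^{\varepsilon/2}}{W_S}\Big(\sum_{f\in E\cap\Lambda_{S'}}w_{S'}(f)+\delta'W_{S'}\Big)\le e^\varepsilon(1+\delta')\big(P_{S'}(E)+\delta'\big).$$
The right side is at most $e^\varepsilon P_{S'}(E)+e(2+\delta')\delta'\le e^\varepsilon P_{S'}(E)+\delta$. This proves privacy.

For accuracy, let $f\in\Lambda_S$ and let $\sigma\subseteq f$ have at most $K$ points. By (S1) and Lemma 2.1(b), $\mathcal H_\sigma$ is nonempty and
$$-\gamma\ell_S^*-d-\tfrac14\le R_S(\sigma)\le d-\gamma\inf_{\mathcal H_\sigma}\ell_S.$$
Hence $\inf_{\mathcal H_\sigma}\ell_S\le\ell_S^*+(2d+1/4)/\gamma<\ell_S^*+\Gamma$. Finally, $\log A\lesssim\log(K/\delta)$ because $K>d$. ∎

### S.1.3 Proof of Theorem 4.2

We use two published facts.

* *Nets* (Blumer et al., 1989). For a set system of VC dimension at most $d$ and any probability measure, some set of at most $Cd\eta^{-1}\log(2/\eta)$ points meets every member of measure greater than $\eta$.
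* *Minimax* (Hanneke et al., 2021). The minimax identity holds for a countable $0/1$ payoff matrix that has no triangular submatrices of unbounded size. This includes every matrix of finite Littlestone dimension.

Put $\eta=\beta/(2m)$. Run Algorithm 1 with $K=\lceil Cd\eta^{-1}\log(2/\eta)\rceil$, where $C$ is large enough that also $K\ge\max\{m,2d+1\}$. Let $f$ be the output.

The disagreement sets $\{x:h(x)\ne f(x)\}$, $h\in\mathcal H$, have the same VC and Littlestone dimensions as $\mathcal H$. Given a probability measure $\mu$ on $\mathcal X$, take a net of at most $K$ points for these sets. By local optimality, some $h\in\mathcal H$ agrees with $f$ on the net, and so $\mu\{h\ne f\}\le\eta$. By the minimax identity, there is a distribution $\nu_f$ on $\mathcal H$ with
$$\sup_x\ \nu_f\{h:h(x)\ne f(x)\}\le2\eta.$$
We fix $\nu_f$ as a function of $f$, $\mathcal H$ and $\eta$ only. Drawing $\widehat h\sim\nu_f$ is then post-processing and preserves privacy.

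With probability at least $1-2\eta m=1-\beta$, the functions $\widehat h$ and $f$ agree on $Y$. Since $|Y|\le K$, Theorem 4.1 supplies $h$ satisfying (5). ∎

### S.1.4 Proof of Theorem 4.3

Let $\ell_S(h)$ count the mistakes of $h$ on the labeled sample. This loss satisfies (1) and depends on at most $n$ values of $h$. Apply Theorem 4.2 with $m=n$ and failure probability $\beta/2$. For $n$ a large enough multiple of the stated bound, $\ell_S(\widehat h)\le\ell_S^*+\alpha n/2$ with probability at least $1-\beta/2$.

In the realizable case $\ell_S^*=0$. If $n\ge C(v\log(1/\alpha)+\log(1/\beta))/\alpha$, then with probability at least $1-\beta/2$ every member of $\mathcal H$ with error above $\alpha$ makes more than $\alpha n/2$ mistakes (Blumer et al., 1989). This condition holds because $v\le d$.

For a general distribution, $n\ge C(v+\log(1/\beta))/\alpha^2$ ensures that all empirical errors are within $\alpha/4$ of the true errors, with probability at least $1-\beta/2$ (Li et al., 2001). The excess error is then at most $\alpha$. ∎

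### S.1.5 Proof of Theorem 4.4

Let $N=\lceil1/\delta\rceil$ and $\mathcal X=([d]\times[N])\cup\{\bot\}$. For $u\in[N]^d$, let $h_u$ be the indicator of $\{(i,u_i):i\in[d]\}$. This class shatters the $d$ points $(i,1)$. Predicting one only at points already seen to be positive makes at most $d$ mistakes. Its Littlestone dimension is therefore $d$.

Draw $u$ uniformly. Give each point $(i,u_i)$ mass $8\alpha/d$, put the remaining mass on $\bot$, and label by $h_u$. A hypothesis $h_{\widehat u}$ with error at most $\alpha$ has at least $7d/8$ correct coordinates. Hence $\mathbb P(\widehat u_i=u_i)\ge(7/8)^2>3/4$ for some $i$.

The number $r$ of occurrences of $(i,u_i)$ in the sample has mean $\mu=8\alpha n/d$, so $\mathbb P(r>2\mu)\le1/2$. Replace these $r$ records by $(\bot,0)$. The modified sample and $r$ are jointly independent of $u_i$, so on this sample the learner guesses $u_i$ with conditional probability $1/N\le\delta$.

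Applying the privacy inequality $r$ times multiplies probabilities by at most $e^{r\varepsilon}$ and adds at most $\delta e^{r\varepsilon}/\varepsilon$. Therefore
$$\frac34\le\frac12+\frac{2\delta}{\varepsilon}e^{2\varepsilon\mu},$$
which rearranges to the claim. ∎

### S.1.6 Proof of Theorem 4.5

*Part (a).* Let $k=\lceil Cv/\alpha^2\rceil$. For every $S$, some $z\in\mathcal X^k$ satisfies $\sup_h|q_S(h)-q_z(h)|\le\alpha/2$ (Li et al., 2001).

Associate with $z\in\mathcal X^k$ the function $g_z(h,i)=h(z_i)$ on the domain $\mathcal H\times[k]$. These functions form a class of Littlestone dimension at most $kd^*$, as one sees by running an optimal online learner for the dual class separately for each $i$. Define
$$\ell_S(g_z)=n\sup_h|q_S(h)-q_z(h)|.$$
This loss depends on $z$ only through $g_z$, takes finitely many values, and satisfies (1). Its minimum is at most $\alpha n/2$.

Apply Theorem 4.1 to this class, with dimension bound $kd^*$ and $K=2kd^*+1$. From its output $f$, form
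$$a(h)=\frac1k\sum_{i=1}^kf(h,i).$$
For each $h$, the function $f$ agrees on the $k$ points of $\{h\}\times[k]$ with some $g_z$ of loss at most $\alpha n/2+\Gamma$. Then $a(h)=q_z(h)$, so $|a(h)-q_S(h)|\le\alpha/2+\Gamma/n$. Since $\Gamma\lesssim kd^*\varepsilon^{-1}\log(kd^*/\delta)$, the assumption on $n$ gives $\Gamma\le\alpha n/2$.

*Part (b).* We alternate private selection with an online learner, as in Hardt et al. (2012) and Bousquet et al. (2020).

By Alon et al. (2021, Theorem 2.4), the dual class has an online learner with expected regret at most $C\sqrt{d^*M}$ over $M$ rounds. Its examples are pairs $(h_s,(1+b_s)/2)$ with $h_s\in\mathcal H$ and $b_s\in\{-1,1\}$. Let $p_s(h)$ be its probability of predicting one at $h$, given the earlier examples. For every sequence of examples and every $x\in\mathcal X$, the regret bound reads
$$\sum_{s\le M}b_s\big(h_s(x)-p_s(h_s)\big)\le C\sqrt{d^*M}.$$
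Choose $M=\lceil4C^2d^*/\alpha^2\rceil$ and average over the records of $S$. This gives
$$\frac1M\sum_{s\le M}b_s\big(q_S(h_s)-p_s(h_s)\big)\le\frac\alpha2.\tag{S7}$$

We choose $(h_s,b_s)$ privately as follows. Round $p_s$ down to a multiple of $\alpha/8$, obtaining $\widetilde p_s$. Adjoin to $\mathcal X$ a set $I$ of $O(1/\alpha)$ new points, one for each pair consisting of a sign and a rounded value. Represent $(h,b)$ by the function that equals $h$ on $\mathcal X$ and is the indicator of the point $(b,\widetilde p_s(h))$ on $I$.

This class depends only on earlier outputs. Its Littlestone dimension is at most $d+1$, since an online learner needs at most one mistake on $I$. The loss
$$\ell_S(h,b)=-nb\big(q_S(h)-\widetilde p_s(h)\big)$$
takes finitely many values, satisfies (1), and is determined by the values on $I$ and on the points of $S$.

Apply Theorem 4.2 with $m=n+|I|$ and
$$\varepsilon_0=\frac{\varepsilon}{\sqrt{8M\log(2/\delta)}},\qquad\delta_0=\frac\delta{2M},\qquad\beta_0=\frac\beta M.$$
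The assumption on $n$ makes the excess loss in (5) at most $\alpha n/4$. Rounding costs at most a further $\alpha/4$ in the averages. So, with probability at least $1-\beta$, in every round
$$b_s\big(q_S(h_s)-p_s(h_s)\big)\ge\sup_h|q_S(h)-p_s(h)|-\frac\alpha2.$$
Output $a=M^{-1}\sum_sp_s$. The last display, (S7) and the triangle inequality give $\sup_h|a(h)-q_S(h)|\le\alpha$.

By advanced composition (Dwork et al., 2010), the $M$ rounds together are private with parameters
$$\varepsilon_0\sqrt{2M\log(2/\delta)}+M\varepsilon_0(e^{\varepsilon_0}-1)\le\varepsilon\qquad\text{and}\qquad M\delta_0+\delta/2=\delta.$$
The function $a$ is computed from their outputs alone, so it is $(\varepsilon,\delta)$-private. ∎
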